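\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Gr}{Gr}
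\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Good reduction of Calabi--Yau threefolds]{Motivic volumes and a good reduction criterion for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a projective degeneration of Calabi--Yau threefolds acquires a smooth filling after a finite base change exactly when, after a finite base change, its motivic zeta function has a single simple pole. The proof rests on a semi-continuity property of stringy Betti numbers, which also yields a numerical criterion for the simultaneous crepant resolution of families of threefolds. An explicit family shows that the good reduction criterion fails in dimension four.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

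\subsection{Background}

A family of varieties with trivial canonical bundle over a punctured curve can be completed in many ways, and one would like to know how good the special fibre can be made. For K3 surfaces this is answered by the theorem of Kulikov and Persson--Pinkham \cite{Kul77,PP81}. The search for equally good models in higher dimension led to the degenerations of Hilbert schemes in \cite{GHH19}, to the relative VGIT which Halle, Hulek and Zhang developed to explain them \cite{HHZ19}, and to the degenerations of generalized Kummer varieties in \cite{HHZ26}.

The first case of the problem is to decide whether the special fibre can be made smooth. For abelian varieties and K3 surfaces this is possible, after a base change, if and only if the monodromy is finite. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV18} proved the same for hyperk\"ahler manifolds, up to birational modification. For the remaining factors in the Beauville--Bogomolov decomposition, the Calabi--Yau manifolds, the monodromy criterion is false already in dimension three; see Friedman \cite{Fri86} and Wang \cite{Wan97,Wan03}. Further obstructions to smooth fillings have recently been obtained from analytic torsion by Eriksson and Freixas i Montplet \cite{EF26}. These results give necessary conditions. Our aim is a condition which is also sufficient, and which assumes nothing about the singularities of a limit.

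We use the motivic volumes $\Vol_d$ of the family. Roughly speaking, $\Vol_d$ measures the set of sections defined over $\CC(\!(t^{1/d})\!)$. The series $\sum_d\Vol_dT^d$ is the motivic zeta function studied by Halle and Nicaise \cite{HN18}, who showed that it has a unique pole whenever an equivariant Kulikov model exists. We prove an implication in the opposite direction, which produces a model from the zeta function.

\subsection{Main results}

We work over $\CC$. Let $(C,0)$ be a smooth pointed curve, which may always be replaced by an \'etale neighbourhood of $0$, and put $C^*=C\setminus\{0\}$. A \emph{Calabi--Yau $n$-fold} is a smooth projective variety of dimension $n\geq3$ with trivial canonical bundle and $H^i(\OO)=0$ for $0<i<n$. A \emph{smooth filling} of a family over $C^*$ is an extension to a smooth projective family over $C$. We write $\LL$ for the class of the affine line.

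\begin{theorem}[Theorem \ref{thm:criterion}]\label{thm:intro1}
A smooth projective family $X\to C^*$ of Calabi--Yau threefolds has a smooth filling if and only if the monodromy around $0$ is trivial on $H^2(X_t,\QQ)$ and there is an integer $a$ with
$$\Vol_{d+1}=\LL^a\,\Vol_d\qquad\text{for all }d\geq1.$$
It suffices that these equalities hold for virtual Poincar\'e polynomials.
\end{theorem}

The monodromy on $H^2$ is always finite, so the first condition disappears after a base change. No condition is imposed on the monodromy on $H^3$.

The proof compares the two ends of the sequence $\Vol_d$. As $d\to\infty$ it converges to Batyrev's stringy invariant of the special fibre of a minimal model. Its extrapolation to $d=0$ is the class of the limit mixed Hodge structure. We show that the two can agree only if the special fibre is smooth. This step does not use the triviality of the canonical bundle, and it gives a second result. For the stringy Betti numbers $b_k^{\st}$, see Definition \ref{def:stringy}.

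\begin{theorem}[Theorem \ref{thm:semicont}]\label{thm:intro2}
Let $\cX\to C$ be a flat projective family of $n$-folds which is smooth over $C^*$. Assume that $X_0$ has Gorenstein canonical singularities and that $H^2(X_t,\OO)=0$ for $t\neq0$. Then
$$b^{\st}_{2n-2}(X_0)\geq b_{2n-2}(X_t).$$
If $n=3$, then the family has a projective simultaneous crepant resolution after a finite base change if and only if
$$b_3^{\st}(X_0)=b_3(X_t)\quad\text{and}\quad b_4^{\st}(X_0)=b_4(X_t).$$
\end{theorem}

This is a three-dimensional counterpart of the simultaneous resolution of Du Val singularities \cite{Bri70}. The singularities of $X_0$ need not be isolated, and they need not be complete intersections. In the last part of the argument we use the vanishing cycle sequence for terminal threefolds, as in the work of Namikawa and Steenbrink \cite{NS95}. For cohomological descriptions of the stringy Hodge numbers of a single variety, we refer to Olano \cite{Ola21}.

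\subsection{Applications}

Theorem \ref{thm:intro1} implies that a degeneration of Calabi--Yau threefolds has potentially good reduction if and only if its zeta function has, after a base change, a single simple pole; see Corollary \ref{cor:pole}.

In higher dimension, the conditions of Theorem \ref{thm:intro1}, together with finite monodromy, still give a model with terminal special fibre (Proposition \ref{prop:terminal}). One cannot ask for more: Theorem \ref{thm:fourfold} gives a family of Calabi--Yau fourfolds with trivial monodromy and constant motivic volume which has no smooth filling after any base change.

We do not obtain a full analogue of Kulikov's theorem for threefolds. Our results concern smooth fillings, and say nothing about the existence of Kulikov models with reducible special fibre. We also leave open whether the motivic volume can be replaced by a condition on periods; see Remark \ref{rmk:open}.

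\subsection{Structure of the paper}

Section \ref{sec:volumes} recalls motivic volumes and determines their behaviour at $d=0$ and $d=\infty$. In Section \ref{sec:semicont} we compute the top stringy Betti numbers of a variety in \S\ref{subsec:top}, compare them with those of a smoothing in \S\ref{subsec:compare}, and prove Theorem \ref{thm:intro2} in \S\ref{subsec:semicont}. Section \ref{sec:application} proves Theorem \ref{thm:intro1} in two steps, in \S\ref{subsec:step1} and \S\ref{subsec:step2}, and ends with the four-dimensional example.

\section{Motivic volumes and their limits}\label{sec:volumes}

Let $t$ be a function on $C$ with divisor $0$ such that $dt$ vanishes nowhere. Up to \'etale localization, every finite base change is of the form $t=s^e$. We denote the pullback of a family $X$ along it by $X(e)$.

Let $\cM$ be the Grothendieck ring of complex varieties with $\LL$ inverted. For a mixed Hodge structure $H$ and a variety $Z$ we put
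$$P(H)=\sum_k\dim\Gr^W_kH\cdot u^k,\qquad P(Z)=\sum_i(-1)^iP(H^i_c(Z)).$$
All cohomology has rational coefficients. The virtual Poincar\'e polynomial $P$ defines a ring homomorphism $\cM\to\ZZ[u,u^{-1}]$ with $P(\LL)=u^2$. If $Z\neq\varnothing$, then $P(Z)$ has degree $2\dim Z$ and positive leading coefficient. Rational functions in $u$ are always expanded in $\ZZ(\!(u^{-1})\!)$, and $O(u^k)$ denotes a series of degree at most $k$.

Let $X\to C^*$ be a smooth projective family of connected $n$-folds. A \emph{model} of $X$ is a normal variety $\cX$, flat and projective over $C$, which restricts to $X$ over $C^*$. We write $H^i_{\lim}$ for $H^i(X_t)$ with its limit mixed Hodge structure, and put
$$P_{\lim}=\sum_i(-1)^iP(H^i_{\lim}).$$
This polynomial does not change under base change. The weights of $H^i_{\lim}$ are symmetric about $i$, and $H^i_{\lim}$ is pure if the monodromy on it is finite.

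For the rest of this section, let $\omega$ be a nowhere vanishing relative $n$-form on $X$.

\begin{definition}
Let $d\geq1$, and let $\mathcal{U}$ be a weak N\'eron model of $X(d)$ over $\CC[\![t^{1/d}]\!]$. The \emph{motivic volume} is
$$\Vol_d=\sum_B\,[B]\,\LL^{-\ord_B\omega}\in\cM,$$
where $B$ runs over the components of the special fibre of $\mathcal{U}$. We put $V_d=P(\Vol_d)$. The \emph{motivic zeta function} of $X$ is $\sum_{d\geq1}\Vol_dT^d$.
\end{definition}

The volume does not depend on $\mathcal{U}$; see \cite{HN18}. In particular, the $d$-th volume of $X(e)$ is $\Vol_{de}$. Replacing $\omega$ by $t^a\omega$ multiplies $\Vol_d$ by $\LL^{-ad}$. Unlike \cite{HN18}, we do not keep track of Galois actions.

For a component $E$ of the special fibre of any model we define
$$N(E)=\ord_E(t),\qquad\nu(E)=1+\ord_E\Big(\omega\wedge\frac{dt}{t}\Big).$$
These numbers depend only on the valuation $\ord_E$. Let $\cY$ be a smooth model whose special fibre $\sum_{i\in I}N_iE_i$ has strict normal crossings, and put $\nu_i=\nu(E_i)$. For $J\subseteq I$, let $E_J^\circ$ be the set of points lying on precisely the components indexed by $J$. It has a natural \'etale cover $\widetilde E_J^\circ$ of degree $\gcd_{j\in J}N_j$. By \cite{NS07,HN18} we have
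\begin{equation}\label{eqn:formula}
\Vol_d=\sum_{\varnothing\neq J\subseteq I}(\LL-1)^{|J|-1}[\widetilde E_J^\circ]\sum_{\substack{k\in\ZZ_{>0}^J\\ \sum k_jN_j=d}}\LL^{-\sum k_j\nu_j}.
\end{equation}

\begin{remark}\label{rmk:degree}
If $E_J^\circ\neq\varnothing$, then the pair $(J,k)$ contributes to $V_d$ a Laurent polynomial of degree $2n-2\sum k_j\nu_j$ with positive leading coefficient. Hence there is no cancellation in the top degree of $V_d$.
\end{remark}

\begin{example}\label{ex:two}
Suppose that the special fibre of $\cY$ is reduced and has two components $E_0$ and $W$, meeting along $D$, with $\nu(E_0)=0$ and $\nu(W)=2$. Then \eqref{eqn:formula} becomes
\begin{equation}\label{eqn:two}
\Vol_d=[E_0\setminus D]+[D](\LL-1)\sum_{k=1}^{d-1}\LL^{-2k}+[W\setminus D]\,\LL^{-2d}.
\end{equation}
This applies to a threefold acquiring a node $x_1^2+\dots+x_4^2=t^2$, after blowing up the singular point. Then $W$ and $D$ are smooth quadrics, and
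$$\Vol_d=[E_0\setminus D]+(1+\LL)-(1+\LL)\,\LL^{1-2d}.$$
Thus the node is visible as a second pole of the zeta function.
\end{example}

The next lemma is a special case of the well-known relation between the zeta function and the motivic nearby fibre.

\begin{lemma}\label{lem:zero}
If $V_d$ is independent of $d$, then $V_d=P_{\lim}$.
\end{lemma}

\begin{proof}
After a base change we may choose $\cY$ with all $N_i=1$. By \eqref{eqn:formula},
$$V_1\cdot\frac{T}{1-T}=\sum_{J\neq\varnothing}(u^2-1)^{|J|-1}P(E_J^\circ)\prod_{j\in J}\frac{u^{-2\nu_j}T}{1-u^{-2\nu_j}T}$$
as rational functions of $T$. Evaluating at $T=\infty$ gives
$$V_1=\sum_{J\neq\varnothing}(1-u^2)^{|J|-1}P(E_J^\circ).$$
The right-hand side equals $P_{\lim}$ by Steenbrink's weight spectral sequence \cite[Chapter 11]{PS08}.
\end{proof}

The behaviour for large $d$ is described by an invariant of Batyrev \cite{Bat98}.

\begin{definition}\label{def:stringy}
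Let $Z$ be a projective variety with Gorenstein canonical singularities. Let $g\colon\widetilde Z\to Z$ be a resolution with $K_{\widetilde Z}=g^*K_Z+\sum_i(a_i-1)D_i$, where $\sum D_i$ has strict normal crossings. The \emph{stringy Poincar\'e function} is
$$P_{\st}(Z)=\sum_JP(D_J^\circ)\prod_{j\in J}\frac{u^2-1}{u^{2a_j}-1},$$
where $J=\varnothing$ is allowed. The \emph{stringy Betti numbers} are defined by the expansion $P_{\st}(Z)=\sum_k(-1)^kb_k^{\st}(Z)u^k$ in $\ZZ(\!(u^{-1})\!)$.
\end{definition}

The function $P_{\st}(Z)$ is independent of $g$. It is therefore unchanged by crepant projective birational morphisms, and equals $P(Z)$ if $Z$ is smooth. By the Poincar\'e duality of \cite{Bat98}, expanding at $u=0$ instead would only exchange the indices $k$ and $2\dim Z-k$.

\begin{lemma}\label{lem:infinity}
Let $\cX$ be a model on which $\omega\wedge dt$ has trivial divisor, and whose special fibre $X_0$ is a variety with Gorenstein canonical singularities. Then $\lim_{d\to\infty}V_d=P_{\st}(X_0)$ in $\ZZ(\!(u^{-1})\!)$.
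\end{lemma}

\begin{proof}
Let $\pi\colon\cY\to\cX$ be a log resolution of $(\cX,X_0)$ which is an isomorphism over $C^*$, and let $E_0$ be the strict transform of $X_0$. Then $N_0=1$, $\nu_0=0$, and
$$K_\cY+E_0=\pi^*(K_\cX+X_0)+\sum_{i\neq0}(\nu_i-1)E_i.$$
The pair $(\cX,X_0)$ is plt by inversion of adjunction \cite[Theorem 5.50]{KM98}. Hence there is $\varepsilon>0$ with $\nu_i\geq\varepsilon N_i$ for all $i\neq0$. By Remark \ref{rmk:degree}, the terms of $V_d$ with $0\notin J$ have degree at most $2n-2\varepsilon d$, so they tend to zero.

If $J=\{0\}\sqcup J'$, then $\widetilde E_J^\circ=E_J^\circ$, and the inner sum in \eqref{eqn:formula} runs over all $k\in\ZZ_{>0}^{J'}$ with $\sum k_jN_j<d$. Summing geometric series, we get
$$\lim_{d\to\infty}V_d=\sum_{J'\subseteq I\setminus\{0\}}P(E^\circ_{\{0\}\cup J'})\prod_{j\in J'}\frac{u^2-1}{u^{2\nu_j}-1}.$$
By adjunction, the relative canonical divisor of $E_0\to X_0$ is $\sum_{i\neq0}(\nu_i-1)E_i|_{E_0}$. So the right-hand side is $P_{\st}(X_0)$.
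\end{proof}

\section{Semi-continuity of stringy Betti numbers}\label{sec:semicont}

In this section we prove Theorem \ref{thm:intro2}, together with the variant needed for Theorem \ref{thm:intro1}. One stringy Betti number detects crepant divisors. For threefolds without such divisors, the next one detects the remaining singular points.

\subsection{General notation}\label{subsec:notation}

Throughout this section, $\cX\to C$ is flat and projective, with connected fibres of dimension $n\geq2$, and its restriction $X\to C^*$ is smooth. We assume that $X_0$ is a variety with Gorenstein canonical singularities and that $H^2(X_t,\OO)=0$ for $t\neq0$.

Then $\cX$ is normal and Gorenstein, and $(\cX,X_0)$ is plt by inversion of adjunction. All these properties are preserved by base change. We will consider the following condition:
\begin{equation}\label{eqn:star}
\text{the map }\Pic(\cX)\otimes\QQ\longrightarrow H^2(X_t)\text{ is surjective.}\tag{$*$}
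\end{equation}
It can be arranged by means of the next lemma, which concerns only $X$ and does not use the assumption on $X_0$.

\begin{lemma}\label{lem:divisors}
The monodromy around $0$ has finite order on $H^2(X_t)$. If it is trivial, then after an \'etale localization every $\QQ$-factorial model of $X$ satisfies \eqref{eqn:star}.
\end{lemma}

\begin{proof}
Since $H^2(X_t,\OO)=0$, the Lefschetz theorem on $(1,1)$-classes identifies $H^2(X_t)$ with the rational N\'eron--Severi group of the geometric generic fibre. The absolute Galois group of $\CC(C)$ acts on this group through a finite quotient. This proves the first claim.

If the monodromy around $0$ is trivial, the corresponding finite cover of $C$ is \'etale over $0$. After passing to it, every class is Galois invariant. By averaging, every class then comes from a $\QQ$-divisor on the generic fibre. The closure of this divisor in a $\QQ$-factorial model is $\QQ$-Cartier.
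\end{proof}

\subsection{The top stringy Betti numbers}\label{subsec:top}

Let $Z$ be a projective $n$-fold with Gorenstein canonical singularities. We write $c(Z)$ for the number of exceptional divisors over $Z$ with discrepancy zero. All of them appear on every resolution, and $c(Z)=0$ if and only if $Z$ is terminal.

\begin{lemma}\label{lem:top}
We have
$$b^{\st}_{2n-2}(Z)=c(Z)+\dim\Gr^W_{2n-2}H^{2n-2}(Z).$$
If $Z$ is terminal, then $P_{\st}(Z)=P(Z)+O(u^{2n-4})$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the singular locus of $Z$, which has dimension at most $n-2$. Choose a projective resolution $\widetilde Z\to Z$ which is an isomorphism outside $\Sigma$, such that the preimage $D=\bigcup D_i$ of $\Sigma$ is a divisor with strict normal crossings.

In Definition \ref{def:stringy}, the term $J=\varnothing$ is $P(Z)-P(\Sigma)=P(Z)+O(u^{2n-4})$. A non-zero term with $J\neq\varnothing$ has degree $2n-2\sum_{j\in J}a_j$, where the $a_j$ are positive integers. So it is $O(u^{2n-4})$ unless $J=\{j\}$ and $a_j=1$, in which case it is $u^{2n-2}+O(u^{2n-3})$. This proves the second assertion. It also shows that $b^{\st}_{2n-2}(Z)-c(Z)$ is the coefficient of $u^{2n-2}$ in $P(Z)$.

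The weights of $H^i(Z)$ are at most $i$, and $H^{2n}(Z)$ is pure of weight $2n$. It remains to prove that $H^{2n-1}(Z)$ is pure of weight $2n-1$. There is an exact sequence of mixed Hodge structures
$$H^{2n-2}(\widetilde Z)\longrightarrow H^{2n-2}(D)\longrightarrow H^{2n-1}(Z)\longrightarrow H^{2n-1}(\widetilde Z).$$
The first map is dual to the cycle class map $\bigoplus_i\QQ D_i\to H_{2n-2}(\widetilde Z)$. The latter is injective, because exceptional divisors are numerically independent by the negativity lemma \cite[Lemma 3.39]{KM98}. So the first map is surjective, and $H^{2n-1}(Z)$ embeds in $H^{2n-1}(\widetilde Z)$.
\end{proof}

\subsection{Comparison with the nearby fibre}\label{subsec:compare}

We use the specialization maps $H^i(X_0)\to H^i_{\lim}$, which are morphisms of mixed Hodge structures.

\begin{proposition}\label{prop:ineq}
Assume \eqref{eqn:star}. Then $H^2_{\lim}$ and $H^{2n-2}_{\lim}$ are pure, the map $H^{2n-2}(X_0)\to H^{2n-2}_{\lim}$ is surjective, and
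$$b^{\st}_{2n-2}(X_0)\geq b_{2n-2}(X_t)+c(X_0).$$
\end{proposition}

\begin{proof}
Let $h$ be the class of a relatively ample line bundle on $\cX$. By the hard Lefschetz theorem, $H^{2n-2}(X_t)=h^{n-2}\cup H^2(X_t)$. So by \eqref{eqn:star}, all classes on $X_t$ of degree $2$ or $2n-2$ are restrictions of classes on $\cX$. Such classes are monodromy invariant and lie in the image of the specialization map. This proves the first two claims. Since morphisms of mixed Hodge structures are strict, we obtain
$$\dim\Gr^W_{2n-2}H^{2n-2}(X_0)\geq b_{2n-2}(X_t).$$
The inequality now follows from Lemma \ref{lem:top}.
\end{proof}

\begin{proposition}\label{prop:smooth}
Assume \eqref{eqn:star} and $n=3$. Each of the following conditions implies that $X_0$ is smooth:
\begin{itemize}
\item[(A)] $b_k^{\st}(X_0)=b_k(X_t)$ for $k=3,4$;
\item[(B)] $P_{\st}(X_0)=P_{\lim}+O(u^2)$.
\end{itemize}
\end{proposition}

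\begin{proof}
\textsc{Step 1.} We show that $X_0$ is terminal. By Proposition \ref{prop:ineq}, $H^i_{\lim}$ is pure for every even $i$. Hence the coefficient of $u^4$ in $P_{\lim}$ is
$$b_4(X_t)-\sum_{i\text{ odd}}\dim\Gr^W_4H^i_{\lim}\ \leq\ b_4(X_t).$$
So either condition gives $b_4^{\st}(X_0)\leq b_4(X_t)$, and Proposition \ref{prop:ineq} yields $c(X_0)=0$.

\textsc{Step 2.} We collect the consequences of Step 1. By Reid's theorem \cite[Corollary 5.38]{KM98}, a Gorenstein terminal threefold has only isolated hypersurface singularities. The Milnor fibre of any smoothing of such a singular point $x$ is a bouquet of $\mu(x)\geq1$ spheres of dimension three. Let $\Phi$ be the direct sum of the third cohomology groups of these Milnor fibres. We must prove that $\Phi=0$.

There is an exact sequence of mixed Hodge structures
\begin{equation}\label{eqn:van}
0\to H^3(X_0)\to H^3_{\lim}\to\Phi\to H^4(X_0)\to H^4_{\lim}\to0,
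\end{equation}
and specialization is an isomorphism in all other degrees; see \cite{Ste83,NS95}. As the singularities are isolated, $H^i(X_0)$ is pure of weight $i$ for $i>3$; see \cite{Ste83} or \cite[Chapter 6]{PS08}. Finally, Lemma \ref{lem:top} gives
\begin{equation}\label{eqn:term}
P_{\st}(X_0)=P(X_0)+O(u^2).
\end{equation}

\textsc{Step 3.} Assume (A). By \eqref{eqn:term} and purity,
$$b_4(X_t)=\dim H^4(X_0),\qquad b_3(X_t)=\dim\Gr^W_3H^3(X_0).$$
The first equality shows that the surjection $H^4(X_0)\to H^4_{\lim}$ in \eqref{eqn:van} is bijective. The second shows the same for the injection $H^3(X_0)\to H^3_{\lim}$. Hence $\Phi=0$.

\textsc{Step 4.} Assume (B). By \eqref{eqn:van} we have $P(\Phi)=P(X_0)-P_{\lim}$, which is $O(u^2)$ by \eqref{eqn:term}. So the weights of $\Phi$ are at most $2$. Those of $H^3(X_0)$ are at most $3$, hence so are those of $H^3_{\lim}$. Since the weights of $H^3_{\lim}$ are symmetric about $3$, it is pure of weight $3$. The neighbours of $\Phi$ in \eqref{eqn:van} are thus pure of weights $3$ and $4$, which forces $\Phi=0$.
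\end{proof}

\subsection{Semi-continuity}\label{subsec:semicont}

By a \emph{projective simultaneous crepant resolution} we mean a projective birational morphism $\cX'\to\cX$ such that $\cX'$ is smooth over $C$ and $X'_t\to X_t$ is a crepant resolution for every $t\in C$.

\begin{theorem}\label{thm:semicont}
In the situation of \S\ref{subsec:notation} we have $b^{\st}_{2n-2}(X_0)\geq b_{2n-2}(X_t)$. If $n=3$, a projective simultaneous crepant resolution exists after a finite base change if and only if $b_k^{\st}(X_0)=b_k(X_t)$ for $k=3,4$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:divisors} we may assume, after a base change, that every $\QQ$-factorial model satisfies \eqref{eqn:star}. Since $\cX$ is klt, it has a small projective $\QQ$-factorialization $g\colon\cX'\to\cX$ by \cite[Corollary 1.4.3]{BCHM10}. It is an isomorphism over the smooth locus, so $\cX'$ is a model of $X$.

As $g$ is small, $X_0'$ is the strict transform of $X_0$, and
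$$K_{\cX'}+X_0'=g^*(K_\cX+X_0).$$
So $(\cX',X_0')$ is plt and $K_{\cX'}$ is Cartier. By adjunction, $X_0'$ has Gorenstein canonical singularities and is crepant over $X_0$. In particular $P_{\st}(X_0')=P_{\st}(X_0)$.

The inequality follows from Proposition \ref{prop:ineq} applied to $\cX'$. If $n=3$ and the two equalities hold, then $X_0'$ is smooth by Proposition \ref{prop:smooth}, and $g$ is the required resolution. Conversely, if $\cX'$ is any simultaneous crepant resolution, then $P_{\st}(X_0)=P(X_0')=P(X_t)$.
\end{proof}

\section{Application to degenerations of Calabi--Yau varieties}\label{sec:application}

We now return to families for which no model is given in advance.

\subsection{Setup}

Let $X\to C^*$ be a smooth projective family of connected $n$-folds with trivial canonical bundle. After shrinking $C$, we fix a nowhere vanishing relative $n$-form $\omega$.

By the minimal model program, $X$ has a \emph{minimal dlt model}; see \cite[\S2.2]{NX16} and the references there. This is a $\QQ$-factorial model $\cX$ such that $(\cX,X_{0,\red})$ is dlt and $K_\cX+X_{0,\red}$ is nef over $C$. The form $\omega\wedge dt/t$ represents this class by the divisor $\sum\nu(E)E$, where $E$ runs over the components of $X_0$. A relatively nef divisor supported on a connected fibre is a multiple of that fibre. Hence there is $m\in\QQ$ with $\nu(E)=mN(E)$ for all these components.

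We choose a projective log resolution $\cY\to\cX$ which is an isomorphism over the locus where the pair has strict normal crossings \cite[Theorem 10.45]{Kol13}. The log discrepancy of a component $E_i$ of its special fibre is $\nu_i-mN_i$. Since the pair is dlt,
\begin{equation}\label{eqn:dlt}
\nu_i\geq mN_i,\quad\text{with equality if and only if $E_i$ is not exceptional.}
\end{equation}
Moreover, if two components of $X_0$ meet, then so do their strict transforms. Indeed, each component of their intersection is a log canonical centre, at whose generic point the pair has strict normal crossings \cite[Theorem 4.16]{Kol13}.

\subsection{From constant volume to a canonical limit}\label{subsec:step1}

The first part of the following proof is a special case of the description of the largest pole and its order in \cite{HN18}.

\begin{proposition}\label{prop:canonical}
Assume that $V_d$ is independent of $d$. Then the special fibre $X_0$ of any minimal dlt model is a variety with Gorenstein canonical singularities, and
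$$P_{\st}(X_0)=P_{\lim}.$$
\end{proposition}

\begin{proof}
Let $E$ be a component of $X_0$. By Remark \ref{rmk:degree} and \eqref{eqn:dlt}, $V_d$ has degree $2n-2md$ whenever $N(E)$ divides $d$. Therefore $m=0$, and every $V_d$ has degree $2n$.

Suppose that $X_0$ is reducible. Since it is connected, two of its components have strict transforms $E_1$ and $E_2$ which meet. For $d=rN_1N_2$, the equation $k_1N_1+k_2N_2=d$ has at least $r-1$ solutions in positive integers. So the coefficient of $u^{2n}$ in $V_d$ is at least $r-1$, which is impossible for large $r$. Hence $X_0$ is irreducible.

Since $V_1$ has degree $2n$, there is a component $E_i$ with $N_i=1$ and $\nu_i=0$. By \eqref{eqn:dlt} it is not exceptional. So $X_0$ is reduced, and $\omega\wedge dt$ has trivial divisor on $\cX$.

It follows that $(\cX,X_0)$ is plt, and that both $K_\cX$ and $X_0$ are Cartier. By \cite[Theorem 5.22 and Proposition 5.51]{KM98}, $\cX$ is Cohen--Macaulay and $X_0$ is normal. By adjunction, $X_0$ is Gorenstein and klt, hence canonical. Lemmas \ref{lem:infinity} and \ref{lem:zero} now give $P_{\st}(X_0)=V_1=P_{\lim}$.
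\end{proof}

\begin{remark}
Proposition \ref{prop:canonical} also applies to families of hyperk\"ahler manifolds, such as Hilbert schemes of points on K3 surfaces. The limit $X_0$ is not uniruled, so by \cite{KLSV18} such a family is bimeromorphic to a smooth one after a base change. For Calabi--Yau manifolds a canonical limit is not enough, and we need the equality $P_{\st}(X_0)=P_{\lim}$ as well.
\end{remark}

\subsection{From a canonical limit to a smooth one}\label{subsec:step2}

We can now prove the main theorem.

\begin{theorem}\label{thm:criterion}
For a smooth projective family $X\to C^*$ of Calabi--Yau threefolds, the following are equivalent:
\begin{itemize}
\item[(i)] $X$ has a smooth filling over an \'etale neighbourhood of $0$;
\item[(ii)] the monodromy around $0$ is trivial on $H^2(X_t)$, and there is $a\in\ZZ$ with $\Vol_{d+1}=\LL^a\Vol_d$ for all $d\geq1$;
\item[(iii)] the monodromy around $0$ is trivial on $H^2(X_t)$, and there is $a\in\ZZ$ with $V_{d+1}=u^{2a}V_d$ for all $d\geq1$.
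\end{itemize}
\end{theorem}

\begin{proof}
If a smooth filling with special fibre $X_0$ exists, the monodromy is trivial, and \eqref{eqn:formula} gives $\Vol_d=[X_0]\LL^{-d\nu(X_0)}$. So (i) implies (ii), and (ii) clearly implies (iii).

Assume (iii). After replacing $\omega$ by $t^a\omega$, the polynomial $V_d$ is independent of $d$. We pass to the \'etale neighbourhood given by Lemma \ref{lem:divisors}, which does not change the volumes, and choose a minimal dlt model $\cX$ over it. This model is $\QQ$-factorial, so it satisfies \eqref{eqn:star}. By Proposition \ref{prop:canonical} it satisfies the assumptions of \S\ref{subsec:notation} and condition (B) of Proposition \ref{prop:smooth}. Hence $X_0$ is smooth, and $\cX$ is a smooth filling.
\end{proof}

We say that the zeta function has a \emph{single simple pole} if it is of the form $Q(T)/(1-\LL^aT^b)$ with $Q\in\cM[T]$, $a\in\ZZ$ and $b\geq1$.

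\begin{corollary}\label{cor:pole}
A smooth projective family $X\to C^*$ of Calabi--Yau threefolds has a smooth filling after a finite base change if and only if, for some $e\geq1$, the motivic zeta function of $X(e)$ has a single simple pole.
\end{corollary}

\begin{proof}
The condition is necessary by Theorem \ref{thm:criterion}. For the converse we may assume that $e=1$. By \eqref{eqn:formula}, the series $\sum V_dT^d$ is a linear combination of products of the functions $u^{-2\nu_j}T^{N_j}/(1-u^{-2\nu_j}T^{N_j})$. So it is regular at $T=\infty$, and the polynomial $(1-u^{2a}T^b)\sum V_dT^d$ has degree at most $b$ in $T$. This means that $V_{d+b}=u^{2a}V_d$ for all $d\geq1$.

Let $r$ be the order of the monodromy on $H^2(X_t)$, which is finite by Lemma \ref{lem:divisors}. Then $X(br)$ satisfies condition (iii) of Theorem \ref{thm:criterion}.
\end{proof}

Part of the argument survives in every dimension.

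\begin{proposition}\label{prop:terminal}
Let $X\to C^*$ be a smooth projective family of Calabi--Yau $n$-folds which satisfies condition (iii) of Theorem \ref{thm:criterion}, and assume that the monodromy around $0$ is finite on all of $H^*(X_t)$. Then, over an \'etale neighbourhood of $0$, it has a model with trivial canonical bundle and Gorenstein terminal special fibre.
\end{proposition}

\begin{proof}
Choose $\cX$ as in the proof of Theorem \ref{thm:criterion}. Since the monodromy is finite, $P_{\lim}=P(X_t)$. So Proposition \ref{prop:canonical} gives $b^{\st}_{2n-2}(X_0)=b_{2n-2}(X_t)$, and Proposition \ref{prop:ineq} gives $c(X_0)=0$.
\end{proof}

\subsection{A family of fourfolds}

In dimension four there is a terminal singularity which the motivic volume does not see.

\begin{theorem}\label{thm:fourfold}
There is a smooth projective family of Calabi--Yau fourfolds over a punctured curve, with trivial local monodromy on rational cohomology and with $\Vol_d\in\cM$ independent of $d$, which has no smooth filling after any finite base change.
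\end{theorem}

\begin{proof}
\textsc{Step 1.} We construct the family. Let $G\subseteq\PP^9$ be the Grassmannian of planes in $\CC^5$, with Pl\"ucker coordinates $x$. Let $\widehat G\subseteq\PP^{10}$ be the projective cone over it, with coordinates $[x:z]$ and vertex $p=[0:1]$. It is Gorenstein, with canonical bundle $\OO(-6)$. Choose general linear forms $\ell_1,\ell_2$ in $x$ and a general quartic through $p$,
$$q=z^3\ell_3(x)+z^2q_2(x)+zq_3(x)+q_4(x).$$
We define
$$\cX=\{\ell_1=0,\ \ell_2=tz,\ q=0\}\subseteq\widehat G\times\AA^1.$$
By Bertini's theorem, $X_0\setminus\{p\}$ is smooth of dimension four.

In the chart $z=1$, the variety $\cX$ is cut out in the affine cone over $G$ by $\ell_1$ and $q$, and $t=\ell_2$. The blow-up of the vertex of this cone is the total space of $\OO_G(-1)$. If $\rho$ is a local fibre coordinate on it, the strict transform $\cY$ of $\cX$ is given by
$$\ell_1=0,\qquad\ell_3+\rho q_2+\rho^2q_3+\rho^3q_4=0,$$
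and $t=\rho\,\ell_2$. So $\cY$ is smooth near its special fibre, which is a reduced divisor $E_0+W$ with strict normal crossings. Here $E_0$ is the strict transform of $X_0$, and
$$W=G\cap\{\ell_1=\ell_3=0\},\qquad D=E_0\cap W=W\cap\{\ell_2=0\}.$$
The tangent cone of $X_0$ at $p$ is the cone over the quintic del Pezzo threefold $D$. In particular $X_0$ is singular.

Let $C\subseteq\AA^1$ be a neighbourhood of $0$ over which all other fibres are smooth. For $t\neq0$, the fibre $X_t$ is a complete intersection of a hyperplane and a quartic in $G$. By adjunction and the Lefschetz hyperplane theorem, it is a Calabi--Yau fourfold with $b_2=1$. The relative canonical bundle of $\cX$ is trivial, and we let $\omega$ be a generator. Since $K_W=\OO_W(-3)$ and $\OO_W(W)=\OO_W(-1)$, the discrepancy of $W$ over $\cX$ is $2$. Hence $\nu(E_0)=0$ and $\nu(W)=2$. It follows that $X_0$ is terminal.

\textsc{Step 2.} We compute the volumes and the monodromy. By Lemma \ref{lem:classes} below,
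$$[D]=(1+\LL)(1+\LL^2),\qquad[W\setminus D]=\LL^2(1+\LL^2).$$
Substituting in \eqref{eqn:two}, we find
\begin{align*}
\Vol_d&=[E_0\setminus D]+(1+\LL^2)(1-\LL^{2-2d})+(1+\LL^2)\LL^{2-2d}\\
&=[E_0\setminus D]+1+\LL^2,
\end{align*}
which is independent of $d$.

The rational cohomology of $D$ is generated by the hyperplane class, so $H^*(W)\to H^*(D)$ is surjective. By the Mayer--Vietoris sequence, $H^i(E_0\cup W)$ is pure of weight $i$. By the local invariant cycle theorem, so is the monodromy invariant part of $H^i_{\lim}$. The monodromy is unipotent, and a non-trivial Jordan block would give an invariant class of weight less than $i$. Hence the monodromy is trivial.

\textsc{Step 3.} Suppose that $X(e)$ has a smooth filling $\cZ$. Both $\cZ$ and $\cX(e)$ have trivial relative canonical bundle, and each forms a plt pair with its special fibre. For either model, this implies that the special fibre is the unique divisor $E$ at which $\nu(E)/N(E)$ is minimal. So the two special fibres define the same valuation, and $\cZ\dashrightarrow\cX(e)$ is an isomorphism in codimension one.

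The generic fibre has Picard number one and $H^1(\OO)=0$, and the special fibres are principal divisors. After shrinking the base, we can therefore choose relatively ample divisors on the two models whose linear equivalence classes correspond. Both models are then the relative $\Proj$ of the same algebra of sections. Thus $\cZ\cong\cX(e)$, which is absurd because $X_0$ is singular.
\end{proof}

It remains to compute the two classes used in Step 2.

\begin{lemma}\label{lem:classes}
Let $G_k$ be a general linear section of $G$ of codimension $k$. Then in $\cM$ we have
$$[G_2]=1+\LL+2\LL^2+\LL^3+\LL^4,\qquad[G_3]=1+\LL+\LL^2+\LL^3.$$
\end{lemma}

\begin{proof}
A hyperplane section of $G$ consists of the isotropic planes of a skew form on $\CC^5$. If the form has rank four, the planes containing its kernel form a $\PP^3$, and the other isotropic planes form an $\AA^2$-bundle over a smooth quadric threefold. So $[G_1]=[\PP^3](1+\LL^2)$.

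The forms of rank two have codimension three. For $k=2,3$, the linear system $\PP^{k-1}$ which cuts out $G_k$ therefore consists of forms of rank four. A family of skew forms of constant rank is Zariski locally trivial. Computing the class of the incidence variety in $G\times\PP^{k-1}$ by means of both projections, we obtain
$$[\PP^{k-1}][G_1]=[\PP^{k-2}][G]+\LL^{k-1}[G_k].$$
The claim follows from $[G]=1+\LL+2\LL^2+2\LL^3+2\LL^4+\LL^5+\LL^6$.
\end{proof}

\begin{remark}\label{rmk:open}
Consider a family of Calabi--Yau threefolds as in \S\ref{subsec:notation} which satisfies \eqref{eqn:star}, and suppose that all specialization maps $H^i(X_0)\to H^i_{\lim}$ are bijective. If $X_0$ is terminal, then \eqref{eqn:van} shows that it is smooth. We do not know whether the same holds for arbitrary canonical $X_0$. A positive answer would lead to a criterion in terms of vanishing cycles and their periods. In our argument it is the motivic volume which excludes crepant divisors.
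\end{remark}

\end{document}
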